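\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sV}{\mathscr V}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Nef}{\mathsf{Nef}}
\newcommand{\Higgs}{\mathsf{Higgs}}
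\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\rank}{rank}

\title[Abundance for nef vector bundles]{Abundance for nef vector bundles and
Higgs fields on the base of a Calabi--Yau fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend generalised abundance on minimal klt pairs from nef line bundles to nef
vector bundles. Up to an \'etale cover and flat line bundles, every nef bundle
arises from orbibundles on the ample model of its adjoint determinant, by twisting
with nilpotent Higgs fields. The main step is an equivalence of categories, valid
for every Calabi--Yau fibration with simply connected total space, between nef
bundles that are numerically flat on the fibres and nef Higgs orbibundles on the
base. For Lagrangian fibrations, the latter are ordinary Higgs bundles on
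projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Abundance in higher rank}

The generalised abundance conjecture of Lazi\'c and Peternell, \cite{LP20}, whose
proof appears in the recent preprint \cite{OAIb}, implies that a nef line bundle
$\sL$ on a minimal variety $X$ comes from the ample model of $K_X+\sL$, up to
multiples and numerical equivalence. For a nef vector bundle, this describes the
determinant and leaves open what the bundle itself looks like. We answer this
question in every rank and dimension.

\begin{thm}[Abundance for nef vector bundles]\label{thm:main}
Let $(X,\Delta)$ be a complex, projective klt pair with $K_X+\Delta$ nef, and let
$\sE$ be a nef vector bundle on $X$. After replacing $X$ by a finite \'etale
cover, there exist a fibration $f:X\to Y$, an ample $\bQ$-divisor $A$ on $Y$ with
$K_X+\Delta+\det\sE\equiv f^*A$, and a decomposition
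\[
\sE\;\cong\;\bigoplus_i\ \sL_i\otimes\Tw(\sG_i,\theta_i),
\]
where $\sL_i$ is a unitary flat line bundle, $\sG_i$ is a nef orbibundle on $Y$,
and $\theta_i$ is a nilpotent Higgs field on $\sG_i$.
\end{thm}

An \emph{orbibundle on $Y$} is a bundle $\sG$ on $X$ that is trivialised, locally
over $Y$, by a finite \'etale cover. This notion accommodates multiple fibres. A
\emph{Higgs field} is an integrable section $\theta$ of $R^1f_*\End\sG$, and the
\emph{twist} $\Tw(\sG,\theta)$ is obtained by adding a form that represents
$\theta$ to the Dolbeault operator of $\sG$. Section~\ref{sec:results} has the
precise formulation.

\subsection{A correspondence along Calabi--Yau fibrations}

Abundance for divisors enters Theorem~\ref{thm:main} only to produce $f$. Our work
concerns a given \emph{Calabi--Yau fibration}, that is, a fibration $f:X\to Y$
from a projective klt pair such that $K_X+\Delta$ is $\bQ$-linearly equivalent to
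a pull-back from $Y$. For simply connected $X$, the result is an equivalence.

\begin{thm}[Nef bundles and Higgs orbibundles]\label{thm:sc}
Let $f:X\to Y$ be a Calabi--Yau fibration with $X$ simply connected. Then twisting
is an equivalence from the category of nef orbibundles on $Y$ with a nilpotent
Higgs field to the category of nef bundles on $X$ with $f$-numerically trivial
determinant.
\end{thm}

\subsection{Applications}

On hyperk\"ahler manifolds, orbibundles and their Higgs fields are classical
objects.

\begin{cor}[Lagrangian fibrations]\label{cor:HK}
Let $f:X\to\bP^n$ be a Lagrangian fibration of a projective hyperk\"ahler
manifold, with $f^*\sO(1)$ primitive in $\Pic(X)$. Then the category of nef
bundles on $X$ whose determinant is a multiple of $f^*\sO(1)$ is equivalent to the
category of Higgs bundles $(G,\theta)$ on $\bP^n$ with $G$ nef.
\end{cor}

According to the recent results summarised in \cite[Sect.~1]{EM26}, the base of a
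Lagrangian fibration is always $\bP^n$ and primitivity is automatic. Our second
application lifts a numerical vanishing statement of Demailly, Peternell and
Schneider, \cite[Cor.~2.6]{DPS94}, to rational equivalence.

\begin{cor}[Vanishing in the Chow ring]\label{cor:chow}
Let $\sE$ be a nef bundle on a simply connected projective manifold with
$K_X\equiv0$. If $c_1(\sE)^k$ is numerically trivial, then every monomial of
degree $k$ in the Chern classes of $\sE$ vanishes in $\mathrm{CH}^k(X)_\bQ$.
\end{cor}

\subsection{Scope of the results}

Higgs fields cannot be avoided. If $f:X\to\bP^1$ is an elliptic K3 surface, then
$R^1f_*\sO_X=\sO(-2)$, and there is an extension
\[
0\to f^*\sO(2)\to\sE\to\sO_X\to0
\]
that splits on no fibre. The bundle $\sE$ is nef, and no finite cover makes it a
pull-back from a curve. Nor can nefness be weakened to numerical flatness on
fibres. If all fibres of $f$ are irreducible and $s_0\ne s_1$ are sections with
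non-torsion difference, then $\sO_X(s_1-s_0)$ has degree zero on every fibre, but
infinite order on the very general one.

We do not claim that the bundles in question are semiample, and we do not classify
nef bundles with ample determinant. Theorem~\ref{thm:main} and
Corollary~\ref{cor:chow} use the preprints \cite{OAIa,OAIb}, whose statements are
recalled in Fact~\ref{fact:ab}. All other results are independent of them.

\subsection{Relation to earlier work}

Nef bundles with numerically trivial determinant are described in \cite{DPS94}.
Iwai and Matsumura, \cite{IM22}, treat determinants of numerical dimension one,
and Lemma~\ref{lem:curve} below is a variant of their filtration theorem. For
divisors that are numerically trivial on fibres, see \cite{Leh15}. Relatively
numerically flat bundles descend along birational morphisms to klt spaces by a
theorem of Greb, Kebekus, Peternell and Taji, \cite{GKPT19}, which we use several
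times. Druel, \cite{Dru21}, extends it to Mori fibrations, and \cite{ZZZ26} has a
K\"ahler version for Higgs bundles. In these situations the fibres are simply
connected, so that flat factors and Higgs fields do not appear.

Unipotent bundles on an abelian variety correspond to commuting nilpotent matrices
by \cite{Muk81}. Relative versions appear in \cite{FMW99} for elliptic fibrations
and in \cite{MSY23} for Lagrangian ones. Our functor is an analogue of the
exponential twisting of \cite{OV07,LSZ15}.

\subsection{Outline}

Section~\ref{sec:prelim} collects conventions and known results, and
Section~\ref{sec:results} states the two theorems behind this introduction.
Section~\ref{sec:rigid} shows that nefness forces the unitary part of a bundle to
be constant along the base. Section~\ref{sec:twist} constructs the correspondence
on an alteration, and Section~\ref{sec:desc} returns from the alteration to the
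singular base. Section~\ref{sec:proofs} assembles the proofs.

\section{Conventions and standard facts}\label{sec:prelim}

\subsection{Conventions}

We work over $\bC$ and use GAGA freely. A \emph{fibration} is a projective,
surjective morphism of normal, quasi-projective varieties with connected fibres.
Boundaries of klt pairs are effective $\bQ$-divisors, and a \emph{klt space} is a
variety that admits a klt boundary. An open set is \emph{big} if its complement has
codimension at least two. A bundle is \emph{unipotent} if it is an iterated
extension of trivial line bundles.

\subsection{Numerically flat bundles}

Given a projective morphism $h$, a bundle is \emph{$h$-numerically flat} if its
pull-back to every smooth, projective curve contracted by $h$ is semistable of
degree zero. A nef bundle has this property if and only if its determinant is
$h$-numerically trivial. Like nefness, the property can be tested after pull-back
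by a projective surjection. It is preserved by duals, tensor and exterior
products, extensions, and quotients by $h$-numerically flat subbundles.

\begin{fact}[{Unitary part, \cite[Thm.~1.18]{DPS94}}]\label{fact:dps}
A numerically flat bundle on a projective manifold $F$ is an iterated extension of
irreducible, unitary flat bundles. \qed
\end{fact}

The direct sum of these factors defines a unitary representation of $\pi_1(F)$,
unique up to conjugation, which we call the \emph{unitary part}.

An effective, vertical divisor $D$ is \emph{very exceptional} for a fibration
$Z\to B$ if every prime divisor of $B$ is the image of a prime divisor of $Z$ that
is not contained in $D$.

\begin{lem}[Zeros and poles]\label{lem:zp}
Let $h:Z\to B$ be a fibration with $Z$ smooth, and let $\sE$ be $h$-numerically
flat.
\begin{enumerate}
\item A section of $\sE$ that vanishes at one point of a fibre vanishes at all
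points of that fibre.
\item A rational section of $\sE$ with very exceptional polar divisor is regular.
In particular, $h_*\sE$ is reflexive.
\end{enumerate}
\end{lem}

\begin{proof}
Line subbundles of $\sE$ on contracted curves have degree at most zero. This gives
(1), as fibres are connected by chains of curves. In (2), let $D$ be the polar
divisor. The map $\sO_Z(-D)\to\sE$ is non-zero at the general point of every
component of $D$, so $D\cdot C\ge0$ for every contracted curve $C$ through such a
point. The negativity lemma for very exceptional divisors,
\cite[Lem.~3.3]{Bir12}, asserts that this forces $D=0$.
\end{proof}

\begin{thm}[{Birational descent, \cite[Thm.~1.2]{GKPT19}}]\label{thm:gkpt}
Let $h:Z\to B$ be a projective, birational morphism of normal, quasi-projective
varieties. If $B$ is a klt space, then every $h$-numerically flat bundle is the
pull-back of a bundle on $B$. \qed
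\end{thm}

An equivariant bundle descends to the quotient by a finite group exactly when all
stabilisers act trivially on its fibres. This gives the following variant.

\begin{cor}[Equivariant descent]\label{cor:gkpt}
Let a finite group $\Gamma$ act on a normal, quasi-projective variety $Z$, and let
$h:Z\to B$ be an invariant, projective morphism to a klt space such that
$Z/\Gamma\to B$ is birational. Then $h^*$ is an equivalence from bundles on $B$ to
$\Gamma$-equivariant, $h$-numerically flat bundles on whose fibres all stabilisers
act trivially. \qed
\end{cor}

\begin{lem}[Monodromy on singular fibres]\label{lem:locsys}
A numerically flat bundle $\sE$ on a reduced, projective scheme $T$ determines a
local system with stalks the fibres of $\sE$. The construction is functorial in
$\sE$, commutes with pull-back, and takes trivial bundles to constant local
systems.
\end{lem}

\begin{proof}
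For smooth $T$, this is Simpson's correspondence applied to $\sE$ with the zero
Higgs field, \cite[Cor.~3.10 and subsequent remarks]{Sim92}. In general, let
$Z\to T$ be the disjoint union of resolutions of the components. The two
pull-backs of the local system from $Z$ to $Z\times_TZ$ have the same stalks. The
identity on stalks is an isomorphism of sheaves, because it becomes one on
resolutions of the components of $Z\times_TZ$, and it visibly satisfies the cocycle
condition. Local systems satisfy descent along proper surjections, so we obtain a
local system on $T$. Its properties can be checked after pull-back to manifolds.
\end{proof}

\subsection{Calabi--Yau fibrations}

\begin{setting}\label{set}
Let $(X,\Delta)$ be a projective klt pair and $f:X\to Y$ a Calabi--Yau fibration.
Fix a resolution $\widetilde X\to X$. Choose a smooth, dense open set
$Y^\circ\subseteq Y$ over which $\widetilde X\to Y$ is smooth, and such that its
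fibres $F_y$ are resolutions of the klt pairs $(X_y,\Delta_y)$. Let
$X^\circ\subseteq\widetilde X$ be the preimage of $Y^\circ$, and write $F$ for a
general $F_y$. As for any fibre bundle, $\pi_1(X^\circ)$ acts on $\pi_1(F)$, in a
way that extends the inner action and lifts conjugation.
\end{setting}

By \cite{Tak03}, we have $\pi_1(\widetilde X)=\pi_1(X)$ and
$\pi_1(F_y)=\pi_1(X_y)$.

\begin{fact}[The general fibre]\label{fact:fibre}
In Setting~\ref{set}, let $F'\to F$ be a connected, finite \'etale cover. Then
$\wedge^2H^1(F',\sO)\to H^2(F',\sO)$ is injective, and every finite-dimensional
representation of $\pi_1(F')$ has virtually abelian image.
\end{fact}

\begin{proof}
The manifold $F'$ resolves a klt pair with numerically trivial log canonical class.
By \cite{Zha05}, a smooth model of its maximal rationally connected quotient has
Kodaira dimension zero. This model has the same fundamental group and Albanese
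variety as $F'$. The Albanese map of $F'$ is thus surjective, \cite{Kaw81}, which
gives the first claim. The second is \cite[Thms.~5.1 and 7.8]{Cam04}.
\end{proof}

\begin{fact}[The base]\label{fact:base}
Let $(Z,\Delta_Z)$ be klt and $h:Z\to V$ a fibration onto an affine variety, with
$K_Z+\Delta_Z\sim_\bQ h^*D$. Then $V$ is a klt space.
\end{fact}

\begin{proof}
This is the affine form of \cite[Thm.~0.2]{Amb05}. Compactify $h$ and add a
vertical divisor at infinity, not necessarily effective, so that $K_Z+\Delta_Z$
remains a pull-back. The canonical bundle formula, \cite{Amb04}, gives a
resolution $\mu:W\to V$ with $\mu^*D\sim_\bQ K_W+B+M$, where $(W,B)$ is sub-klt,
$\mu_*B\ge0$, and $M$ is $\mu$-nef. Since $\mu$ is birational and $V$ affine, there
exists $0\le M'\sim_\bQ M$ with $(W,B+M')$ sub-klt. Then $(V,\mu_*(B+M'))$ is klt.
\end{proof}

\begin{fact}[{Abundance for divisors, \cite{OAIa,OAIb}}]\label{fact:ab}
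Let $(X,\Delta)$ be a projective klt pair with $K_X+\Delta$ nef. Then $K_X+\Delta$
is semiample. If $M$ is a nef $\bQ$-Cartier divisor, then $K_X+\Delta+M$ is
numerically equivalent to a semiample $\bQ$-divisor. \qed
\end{fact}

\section{Formulation of the results}\label{sec:results}

We work in Setting~\ref{set} from now on, and write $\Nef(X/Y)$ for the category of
nef, $f$-numerically flat bundles on $X$.

\subsection{Orbibundles and Higgs fields}

\begin{defn}[Orbibundle]
An \emph{orbibundle on $Y$} is a bundle $\sG$ on $X$ such that every $y\in Y$ has
an \'etale neighbourhood $V$ for which $\sG$ becomes trivial on a finite \'etale
cover of $X\times_YV$.
\end{defn}

\begin{rem}\label{rem:orbi}
Taking the cover to be Galois and passing to its Stein factorisation $V_1\to V$,
we see that $\sG$ comes from an equivariant bundle on the orbifold chart $V_1$.
Linearising the action, we also see that $\sG$ is a flat bundle with finite
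monodromy over a Euclidean neighbourhood of $y$.
\end{rem}

\begin{defn}[Nilpotent Higgs field]
Let $\sG$ be an orbibundle of rank $r$, and let $\theta$ be a global section of
$(R^1f_*\End\sG)/\mathrm{torsion}$. For general $y$ and a connected, finite
\'etale cover $\widehat F\to X_y$ that trivialises $\sG$, the section defines a
linear map $H^1(\widehat F,\sO)^*\to\End(\bC^r)$. We call $\theta$ a
\emph{nilpotent Higgs field} if the image consists of commuting, nilpotent
matrices. Morphisms are bundle maps that commute with the Higgs fields.
\end{defn}

The condition is independent of $\widehat F$, since pull-back on $H^1(\sO)$ is
injective.

\begin{defn}[Level]
A \emph{level} is a subgroup $N\subseteq\pi_1(F)$ of finite index that is
invariant under $\pi_1(X^\circ)$. By parallel transport, it defines Galois covers
$F'_y\to F_y$ for all $y\in Y^\circ$. We write $\Nef_N\subseteq\Nef(X/Y)$ for the
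full subcategory of bundles whose pull-back to $F'_y$ is unipotent for a
Zariski-dense set of points $y$. We write $\Higgs_N$ for the category of
orbibundles in $\Nef_N$ equipped with a nilpotent Higgs field.
\end{defn}

\subsection{Main results}

\begin{thm}[Splitting off flat line bundles]\label{thm:split}
In Setting~\ref{set}, the following holds.
\begin{enumerate}
\item Let $\sE\in\Nef(X/Y)$. After replacing $X$ by a finite \'etale cover and $f$
by the Stein factorisation, there exist a level $N$, unitary flat line bundles
$\sL_i$ on $X$ and bundles $\sE_i\in\Nef_N$ such that
$\sE\cong\bigoplus_i\sL_i\otimes\sE_i$.
\item If $X$ is simply connected, then the group of coinvariants
$\Lambda:=H_1(F,\bZ)_{\pi_1(Y^\circ)}$ is finite, and $\Nef(X/Y)=\Nef_N$ for
$N:=\ker\bigl(\pi_1(F)\to\Lambda\bigr)$.
\end{enumerate}
\end{thm}

\begin{thm}[The correspondence]\label{thm:corr}
For every level $N$, there is a rank-preserving equivalence
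$\Tw:\Higgs_N\to\Nef_N$ with $\Tw(\sG,0)=\sG$. On an alteration $g:X'\to X$ that
depends only on $N$, the bundle $g^*\Tw(\sG,\theta)$ is the smooth bundle $g^*\sG$
with Dolbeault operator $\dbar+\theta(\eta)$, where $\eta$ is the form of
Construction~\ref{cons:tw}.
\end{thm}

The functor depends on the choice of $X'$ and $\eta$. Both theorems are shown in
Section~\ref{sec:proofs}.

\section{Rigidity of the unitary part}\label{sec:rigid}

\subsection{Fibrations over curves}

\begin{lem}[Nef bundles over a curve]\label{lem:curve}
Let $h:Z\to B$ be a fibration from a projective manifold of dimension $n\ge2$ to a
curve, and let $\sE$ be nef and $h$-numerically flat. Then $\sE$ has a filtration
by subbundles whose quotients are unitary flat on $Z\setminus h^{-1}(b)$, for
every $b\in B$.
\end{lem}

\begin{proof}
Let $\Phi_0$ be the class of a fibre and let $A$ be ample. By the Hodge index
theorem, a divisor class $\alpha$ with $\alpha\cdot\Phi_0\cdot A^{n-2}=0$ satisfies
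\begin{equation}\label{eq:hi}
\alpha^2\cdot A^{n-2}\le0,\quad\text{with equality only if }\alpha\in\bR\cdot\Phi_0.
\end{equation}
Hence $c_1(\sE)$ is a non-negative multiple of $\Phi_0$. Nefness gives
$0\le c_2(\sE)\cdot A^{n-2}\le c_1(\sE)^2\cdot A^{n-2}$,
\cite[Cor.~2.6]{DPS94}, so that $ch_2(\sE)\cdot A^{n-2}=0$.

Take $A=H+m\Phi_0$, with $H$ ample and $m\gg0$. A subsheaf $S\subseteq\sE$ has
degree
\[
\deg_AS=c_1(S)\cdot H^{n-1}+(n-1)m\cdot c_1(S)\cdot\Phi_0\cdot H^{n-2}.
\]
The first term is bounded above independently of $S$. The integer
$c_1(S)\cdot\Phi_0\cdot H^{n-2}$ is at most zero, because $\sE$ is semistable on
general fibres. It therefore vanishes whenever $\deg_AS\ge0$.

Refine the Harder--Narasimhan filtration of $\sE$ to a filtration by saturated
subsheaves $\sE_j$ with $A$-stable quotients $\sQ_j$. Each $\sE_j$ has slope at
least $\mu_A(\sE)\ge0$, so \eqref{eq:hi} applies to $c_1(\sQ_j)$. The Bogomolov
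inequality now gives
\[
2\rank(\sQ_j)\cdot ch_2(\sQ_j)\cdot A^{n-2}\le c_1(\sQ_j)^2\cdot A^{n-2}\le0.
\]
As the numbers $ch_2(\sQ_j)\cdot A^{n-2}$ add up to zero, equality holds
throughout. In particular, $c_1(\sQ_j)\in\bR\cdot\Phi_0$.

The map $\det\sE_j\to\wedge^{\rank\sE_j}\sE$ is thus a section of an
$h$-numerically flat bundle. It vanishes on no divisor, hence nowhere by
Lemma~\ref{lem:zp}. It defines a section of the Grassmann bundle, so $\sE_j$ is a
subbundle. The bundles $\sQ_j$ are stable and attain equality in the Bogomolov
inequality. By the theorems of Uhlenbeck--Yau and Kobayashi--L\"ubke, they carry
projectively flat Hermitian metrics. After a conformal change, the curvature is
$h^*\beta\cdot\mathrm{Id}$ for a $(1,1)$-form $\beta$ on $B$. This form is
$\partial\dbar$-exact on $B\setminus\{b\}$, so a second conformal change makes the
metric flat over $B\setminus\{b\}$.
\end{proof}

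\subsection{Fibrations over arbitrary bases}

\begin{prop}[Rigidity]\label{prop:rigid}
Let $\sE\in\Nef(X/Y)$, and let $\rho_y$ be the unitary part of its pull-back to
$F_y$. For general $y$, set $\rho:=\rho_y$ and $P:=\rho(\pi_1(F_y))$.
\begin{enumerate}
\item The conjugacy class of $\rho$ is invariant under $\pi_1(X^\circ)$.
\item The induced action of $\pi_1(X^\circ)$ on $P$ factors via $\pi_1(X)$.
\item For a Zariski-dense set of points $y'$, the representation $\rho_{y'}$ is the
parallel transport of $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $0<\dim Y<\dim X$. Flattening and resolving, we find a
birational model $f_1:X_1\to Y_1$ of $\widetilde X\to Y$, unchanged over
$Y^\circ$, with the following properties. The varieties $X_1$ and $Y_1$ are
smooth, $X_1$ dominates $\widetilde X$, and the strict transform of every
divisorial component $D$ of $\widetilde X\setminus X^\circ$ maps onto a divisor of
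$Y_1$.

Let $B\subseteq Y_1$ be a general complete intersection curve of high degree. By
Bertini, $Z:=f_1^{-1}(B)$ is smooth and meets each $D$ transversally at a general
point. By Lefschetz, $\pi_1(B\cap Y^\circ)\to\pi_1(Y^\circ)$ is surjective. A
general point $y$ lies on such curves, and they join it to a Zariski-dense set of
points $y'$.

Remove from $Z$ the fibre over a point of $B\cap Y^\circ$ other than $y$ and $y'$,
and call the result $Z^*$. Lemma~\ref{lem:curve} gives a unitary representation
$\widetilde\rho$ of $\pi_1(Z^*)$ that restricts to $\rho_y$ and $\rho_{y'}$. This
proves (3). The group $\pi_1(Z^*\cap X^\circ)$ surjects onto $\pi_1(X^\circ)$, and
its elements $\gamma$ satisfy
\[
\rho(\gamma\cdot a)=\widetilde\rho(\gamma)\,\rho(a)\,\widetilde\rho(\gamma)^{-1}
\quad\text{for all }a\in\pi_1(F_y).
\]
This proves (1). A meridian of $D$ is represented by a loop $\gamma$ that is
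trivial in $Z^*$, so it acts trivially on $P$. These meridians normally generate
the kernel of $\pi_1(X^\circ)\to\pi_1(\widetilde X)=\pi_1(X)$, which proves (2).
\end{proof}

\section{Twisting on an alteration}\label{sec:twist}

Fix a level $N$ throughout this section.

\subsection{Construction of the alteration}

\begin{lem}[Good models]\label{lem:model}
There exist a finite group $\Gamma$ and a $\Gamma$-equivariant diagram
\[
\xymatrix{X'\ar[r]^g\ar[d]_{f'}&X\ar[d]^f\\ Y'\ar[r]_h&Y,}
\]
with $X'$ and $Y'$ projective manifolds and $\Gamma$ acting trivially on $X$ and
$Y$, such that the following holds.
\begin{enumerate}
\item The map $X'/\Gamma\to X$ is birational and $h$ is generically finite.
\item The map $f'$ is a fibration with a rational section $\sigma$. It is smooth
outside of an snc divisor of $Y'$, with fibres the covers $F'_y$.
\item The sheaf $\sH:=R^1f'_*\sO_{X'}$ is locally free, and $\sV:=\sH^*$ is nef.
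\end{enumerate}
\end{lem}

\begin{proof}
Shrinking $Y^\circ$, choose a connected multisection $T$ of $X^\circ\to Y^\circ$
that is finite and \'etale. Then $\pi_1(X^\circ\times_{Y^\circ}T)=
\pi_1(F)\rtimes\pi_1(T)$. Let $\Pi_0\subseteq\pi_1(T)$ be the kernel of the action
on $H^1(N,\bZ/3)$. The normal core of $N\rtimes\Pi_0$ in $\pi_1(X^\circ)$ has
finite index and contains $N$, so it equals $N\rtimes\Pi_1$ for some
$\Pi_1\subseteq\Pi_0$. It defines a Galois cover of $X^\circ$, whose group we call
$\Gamma$. This cover is smooth over the cover of $T$ defined by $\Pi_1$, has
fibres $F'_y$, and has a section. Equivariant compactification and resolution give
(1) and (2).

The local monodromies of $R^1f'_*\bZ$ are quasi-unipotent and trivial modulo three,
hence unipotent. By \cite[Thm.~2.6]{Kol86}, the sheaf $\sH$ is the quotient of the
canonical extension by its Hodge subbundle. Its dual is nef by the semipositivity
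theorem, \cite{Kaw81,FFS14}.
\end{proof}

Resolving $\sigma$, we obtain a manifold $Y''$ and a morphism
$\widetilde\sigma:Y''\to X'$ such that $\nu:=f'\circ\widetilde\sigma$ is
birational. Since $R\nu_*\sO_{Y''}=\sO_{Y'}$, we find that
\begin{equation}\label{eq:split}
\sO_{Y'}\to Rf'_*\sO_{X'}\quad\text{is split injective.}
\end{equation}

\begin{lem}[Filtrations in codimension one]\label{lem:codim1}
Let $\sL_1,\dots,\sL_m$ be numerically trivial line bundles on $X'$, and let $\sE'$
be $f'$-numerically flat. Assume that $\sE'$ is an iterated extension of the
$\sL_i$ on a Zariski-dense set of smooth fibres. Then a big open subset of $Y'$ is
covered by affine open sets over which $\sE'$ is an iterated extension of the
$\sL_i$.
\end{lem}

\begin{proof}
We work near the generic point of a prime divisor $D\subset Y'$ and shrink freely.
The component $Q$ of $f'^*D$ met by $\sigma$ has multiplicity one. By
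semicontinuity, $f'_*(\sL_i^*\otimes\sE')$ has a non-zero section $s$ for some
$i$. Divide $s$ by a power of an equation of $D$ so that it has order zero along
$Q$. Its polar divisor is then very exceptional. By Lemma~\ref{lem:zp}, the section
is regular, and it has no zero on the fibres over general points of $D$. It thus
defines a subbundle $\sL_i\subseteq\sE'$. By Fact~\ref{fact:dps} and uniqueness of
the unitary part, the quotient satisfies the assumptions again. Conclude by
induction on the rank.
\end{proof}

\subsection{The twisting functor}

\begin{construction}\label{cons:tw}
By \eqref{eq:split} and the Leray spectral sequence, the identity in
$H^0(Y',\sV\otimes\sH)$ lifts to $H^1(X',f'^*\sV)$. Represent a lift by a
$\dbar$-closed $(0,1)$-form $\eta$ with values in $f'^*\sV$. Averaging, we may
assume that $\eta$ is $\Gamma$-invariant.

A \emph{nilpotent $\sH$-Higgs bundle} on a Euclidean open set $V\subseteq Y'$ is a
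holomorphic bundle $G$ with a map $\theta:\sV\to\End G$ whose image consists of
commuting, nilpotent endomorphisms. The operator $\dbar+\theta(\eta)$ on the smooth
bundle $f'^*G$ has square $\theta(\dbar\eta)+\theta(\eta)\wedge\theta(\eta)=0$. It
defines a holomorphic bundle $\Phi(G,\theta)$ on $f'^{-1}(V)$.
\end{construction}

\begin{lem}[Twisting preserves slopes]\label{lem:HN}
Let $(G,\theta)$ be a nilpotent $\sH$-Higgs bundle on $Y'$ and let $C\to X'$ be a
morphism from a smooth, projective curve. Then the pull-backs of $\Phi(G,\theta)$
and $f'^*G$ to $C$ have the same Harder--Narasimhan polygon.
\end{lem}

\begin{proof}
Pull everything back to $C$, and let $A\subseteq G$ be the maximal destabilising
subbundle, of slope $\mu$. Since $\mu^{\max}(\sH)\le0$, the map
$A\to(G/A)\otimes\sH$ vanishes. The kernel $K$ of $\theta:A\to A\otimes\sH$ is a
subbundle, and is non-zero because commuting nilpotent matrices have a common
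kernel. Subsheaves of $A\otimes\sH$ have slope at most $\mu$, so $K$ is semistable
of slope $\mu$. As $\theta$ vanishes on $K$, it is also a holomorphic subbundle of
the twist, with unchanged holomorphic structure. Repeating the argument with $G/K$,
we filter both bundles with the same semistable quotients, of non-increasing slope.
\end{proof}

\begin{prop}[The correspondence on the alteration]\label{prop:alt}
The functor $\Phi$ is an equivalence from nilpotent $\sH$-Higgs bundles on $Y'$ to
$f'$-numerically flat bundles on $X'$ that are unipotent on a Zariski-dense set of
smooth fibres.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:alt}}

For each $z\in Y'$, there is a full flag $G_\bullet$ in the fibre $G_z$ with
$\theta(v)G_j\subseteq G_{j-1}$ for all $v\in\sV_z$. So $\Phi(G,\theta)$ is
unipotent on every manifold that maps to a fibre, and $\Phi$ takes values in the
stated category.

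\subsubsection*{Step 1: Full faithfulness}
We prove this over any Euclidean open set $V$. Since $\Phi$ commutes with forming
$\Hom$-bundles, it suffices to show that every holomorphic section $s$ of
$\Phi(G,\theta)$ is the pull-back of a section of $G$ killed by $\theta$.

On a smooth fibre $F'$ over $z$, the section is a smooth map $s:F'\to G_z$ with
$\dbar s=-\theta(\eta)s$. Suppose that $s$ is congruent to a constant $s_0$ modulo
$G_j$. Then $\dbar s\equiv-\theta(\eta)s_0$ modulo $G_{j-1}$. The components of
$\eta|_{F'}$ represent a basis of $H^1(F',\sO)$, so $\theta(v)s_0\in G_{j-1}$ for
all $v$. Modulo $G_{j-1}$, the map $s$ is therefore holomorphic, hence constant. By
descending induction, $s$ is constant on $F'$ and killed by $\theta$. By
continuity, $\theta(\eta)s=0$ on all of $f'^{-1}(V)$. So $s$ is a holomorphic
section of $f'^*G$, and it comes from $G$.

\subsubsection*{Step 2: Local normal form}
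Let $V$ be a connected Stein open set on which $\sH$ is free, and set
$W:=f'^{-1}(V)$. The components $\eta_1,\dots,\eta_q$ of $\eta$ represent an
$\sO(V)$-basis of $H^1(W,\sO)$. The classes of $\eta_k\wedge\eta_l$, for $k<l$, are
$\sO(V)$-linearly independent in $H^2(W,\sO)$, because they are independent on
general fibres by Fact~\ref{fact:fibre}.

We claim that every unipotent bundle on $W$ is in the essential image of $\Phi$.
Such a bundle is given by an operator $\dbar+\xi$, where $\xi$ is a strictly upper
triangular matrix of $(0,1)$-forms with $\dbar\xi+\xi\wedge\xi=0$. Assume
inductively that $\xi_{ab}\in\sum_k\sO(V)\,\eta_k$ whenever $b-a<m$. If $b-a=m$,
then
\[
\dbar\xi_{ab}=-\sum_{a<c<b}\xi_{ac}\wedge\xi_{cb}
=\sum_{k<l}u_{kl}\,\eta_k\wedge\eta_l,\qquad u_{kl}\in\sO(V).
\]
By independence, all $u_{kl}$ vanish. So $\xi_{ab}$ is closed, and
$\xi_{ab}=\sum_kt_k\eta_k+\dbar v_{ab}$ with $t_k\in\sO(V)$. The gauge
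transformation given by $\mathrm{Id}-(v_{ab})_{b-a=m}$ removes the terms
$\dbar v_{ab}$ and leaves the entries with $b-a<m$ unchanged. We arrive at
$\xi=\sum_k\theta_k\eta_k$, with $\theta_k$ strictly upper triangular and
holomorphic on $V$. The equation $\xi\wedge\xi=0$ says that the $\theta_k$ commute.

\subsubsection*{Step 3: Extension in codimension two}
Let $\sE'$ be in the target category. By Lemma~\ref{lem:codim1} and Step~2, it is
locally in the image of $\Phi$ over a big open set $Y'_0$, over which we may assume
that $\nu$ is an isomorphism. By Step~1, the local Higgs bundles glue to a pair
$(G,\theta)$ on $Y'_0$, with $\Phi(G,\theta)\cong\sE'$ over $Y'_0$.

The bundle $\widetilde\sigma^*\sE'$ is $\nu$-numerically flat. By
Theorem~\ref{thm:gkpt}, it equals $\nu^*G_\sigma$ for a bundle $G_\sigma$ on $Y'$.
If $V\subseteq Y'$ is Stein, then $H^1(\nu^{-1}V,\nu^*\sV)=0$, so that
$\widetilde\sigma^*\eta=\dbar u$ over $V$. On $V\cap Y'_0$, we obtain a holomorphic
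isomorphism
\[
\exp\theta(u):\ G_\sigma\cong\bigl(G,\ \dbar+\theta(\sigma^*\eta)\bigr)
\longrightarrow(G,\dbar).
\]
By Hartogs' theorem, the direct image of $G$ on $Y'$ is therefore locally free, and
$\theta$ extends to it. The isomorphism $\Phi(G,\theta)\cong\sE'$ and its inverse
are sections over $Y'_0$ of direct images of $f'$-numerically flat bundles. These
direct images are reflexive by Lemma~\ref{lem:zp}, so both maps extend to $X'$.
\qed

\section{Descent to the base}\label{sec:desc}

\begin{prop}[Recognising orbibundles]\label{prop:orbi}
In the setting of Lemma~\ref{lem:model}, let $\sG$ be an $f$-numerically flat
bundle on $X$ such that $g^*\sG$ is the pull-back of a bundle on $Y'$. Then $\sG$
is an orbibundle on $Y$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:orbi}}

Fix a point $y\in Y$. We shrink neighbourhoods of $y$ without further mention.

\subsubsection*{Step 1: Choice of a chart}
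Let $T$ be the reduced fibre of $f$ over $y$, and consider the local system
attached to $\sG|_T$ in Lemma~\ref{lem:locsys}. By Selberg's lemma, its monodromy
group becomes torsion free on a connected, finite \'etale cover $T_1\to T$. By
proper base change, this cover extends to a connected, finite \'etale cover
$X_1\to X\times_YV$, for an affine \'etale neighbourhood $V$ of $y$. Let
$X_1\to V_1\to V$ be the Stein factorisation, and let $y_1\in V_1$ be the unique
point over $y$. By Fact~\ref{fact:base}, $V_1$ is a klt space.

\subsubsection*{Step 2: A Galois alteration}
Take a Galois extension of $\bC(X_1)$, with finite group $\Gamma_2$, that contains
the function field of a dominating component of $X_1\times_XX'$. Choose normal,
$\Gamma_2$-equivariant models $X_2$ of this field and $Y_2$ of the algebraic
closure of $\bC(V_1)$ in it, projective over $X_1$ and $V_1$ respectively. Taking
the models high enough, we obtain a fibration $f_2:X_2\to Y_2$ with a morphism to
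the fibration $f'$. The pull-back of $\sG$ to $X_2$ is then of the form
$f_2^*G_2$. The bundle $G_2$ is its direct image, hence equivariant, and it is
numerically flat over $V_1$. The map $Y_2/\Gamma_2\to V_1$ is birational.

\subsubsection*{Step 3: Stabilisers}
Let $z\in Y_2$ lie over $y_1$, and let $\gamma\in\Gamma_2$ fix $z$. On the
connected, reduced fibre $T_z$ of $f_2$, the bundle $\sG$ is trivial, and its local
system is constant with stalk $(G_2)_z$. A path in $T_z$ from a point $t$ to
$\gamma t$ projects to a loop in $T_1$ whose monodromy is conjugate to the action
of $\gamma^{-1}$ on $(G_2)_z$. This monodromy has finite order, so it is trivial
by Step~1.

\subsubsection*{Step 4: End of proof}
The set of points of $Y_2$ whose stabiliser acts non-trivially on $G_2$ is closed
and misses the fibre over $y_1$. We may thus assume that it is empty. By
Corollary~\ref{cor:gkpt}, the equivariant bundle $G_2$ comes from a bundle on
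$V_1$, which we may assume to be trivial. The pull-back of $\sG$ to $X_2$ then has
a $\Gamma_2$-invariant frame. This frame descends to the normal variety $X_1$. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:split} (``Splitting off flat line bundles'')}

Given $\sE\in\Nef(X/Y)$, we use the notation of Proposition~\ref{prop:rigid}. Recall
from \cite[Thm.~4.1.1]{Del71} that every monodromy-invariant class in $H^1(F,\bR)$
extends to $\widetilde X$.

\subsubsection*{Step 1: The simply connected case}
If $X$ is simply connected, then there are no non-zero invariant classes, so
$\Lambda$ is finite. The group $\pi_1(X^\circ)$ acts trivially on $P$. Since its
action includes the inner automorphisms, $P$ is abelian and $\rho$ factors via
$\Lambda$. Statement (2) now follows from Proposition~\ref{prop:rigid}(3) and
Fact~\ref{fact:dps}.

\subsubsection*{Step 2: Construction of the flat line bundles}
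In general, Fact~\ref{fact:fibre} shows that $P$ has a characteristic, free abelian
subgroup $P_0$ of finite index. The group $\pi_1(X)$ permutes the finitely many
characters of the faithful representation $\rho|_{P_0}$, so it acts on $P_0$ via a
finite quotient. Pass to the \'etale cover of $X$ given by the kernel of this
action. This replaces $P$ by the centraliser of $P_0$, and preserves Items (1) and
(3) of Proposition~\ref{prop:rigid}. Now $P_0$ is central in $P$ and fixed
pointwise by $\pi_1(X^\circ)$.

By transfer, restriction $\Hom(P,\bR)\to\Hom(P_0,\bR)$ is bijective. The subspace
$\Hom(P,\bR)\subseteq H^1(F,\bR)$ therefore consists of invariant classes, which
extend to $\widetilde X$. Exponentiating, we see that every unitary character of
$P_0$ is induced by a unitary character of $\pi_1(X)$. Choose representatives
$\chi_1,\dots,\chi_m$ for the characters in $\rho|_{P_0}$ modulo characters of
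finite order, and let $\sL_1,\dots,\sL_m$ be corresponding flat line bundles on
$X$. For a suitable $k>0$, the restriction of $\rho$ to the level
$N:=\rho^{-1}(k\cdot P_0)$ is a sum of the $\chi_i$. So $\sE$ is an iterated
extension of the $\sL_i$ on $F'_y$, for a Zariski-dense set of $y$.

\subsubsection*{Step 3: Vanishing of extensions}
Choose a model as in Lemma~\ref{lem:model}. For $i\ne j$, the bundle
$\sM:=g^*(\sL_i\otimes\sL_j^*)$ is given on a general fibre $F'$ by a character
$\chi$ of infinite order. In particular, $f'_*\sM=0$. A class in $H^1(F',\chi)$
defines a two-dimensional representation of $\pi_1(F')$. By Fact~\ref{fact:fibre},
it is abelian on a subgroup of finite index, where it splits because $\chi$ remains
non-trivial. Restriction to subgroups of finite index is injective on cohomology,
so $H^1(F',\chi)=0$. Hodge decomposition gives $H^1(F',\sM)=0$.

All sheaves $R^af'_*(\omega_{X'}\otimes\sM^*)$ are torsion free,
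\cite[Cor.~10.15]{Kol95}, and hence locally free on a big open set. By duality,
$R^1f'_*\sM$ is locally free there, so it vanishes there.

\subsubsection*{Step 4: End of proof}
By Lemma~\ref{lem:codim1} and Step~3, over a big open subset of $Y'$ the bundle
$g^*\sE$ is the direct sum, in a unique way, of subbundles that are locally
iterated extensions of a single $g^*\sL_i$. The projectors extend to $X'$ by
Lemma~\ref{lem:zp}. They are $\Gamma$-invariant by uniqueness, so they descend to
$X$. Writing their images as $\sL_i\otimes\sE_i$, we have $\sE_i\in\Nef_N$. \qed

\subsection{Proof of Theorem~\ref{thm:corr} (``The correspondence'')}

Choose $X'$, $Y'$ and $\eta$ as in Section~\ref{sec:twist}. Let $\mathsf C$ be the
category of $\Gamma$-equivariant, nilpotent $\sH$-Higgs bundles $(G,\theta)$ on
$Y'$ such that $G$ is nef and $h$-numerically flat, and such that the stabiliser of
every $x\in X'$ acts trivially on $G_{f'(x)}$. We identify $\mathsf C$ with both
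categories in the theorem.

\subsubsection*{Step 1: Comparison with $\Nef_N$}
Since $\eta$ is invariant, the equivalence of Proposition~\ref{prop:alt} extends to
equivariant objects. The bundles $\Phi(G,\theta)$ and $f'^*G$ have the same
underlying equivariant smooth bundle, so stabilisers act trivially on one if and
only if they do on the other. By Lemma~\ref{lem:HN}, one is nef, respectively
numerically flat over $Y$, if and only if the other is. Numerical flatness over $Y$
implies numerical flatness over $X$. Corollary~\ref{cor:gkpt}, applied to $g$, now
shows that $\Phi$ induces an equivalence $\mathsf C\to\Nef_N$.

\subsubsection*{Step 2: Objects with vanishing Higgs field}
Under this equivalence, objects of the form $(G,0)$ correspond to orbibundles by
Proposition~\ref{prop:orbi}. Conversely, an orbibundle in $\Nef_N$ is both
unipotent and unitary flat on a general fibre of $f'$, hence trivial there. Step~1
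in the proof of Proposition~\ref{prop:alt} shows that it corresponds to an object
with $\theta=0$.

\subsubsection*{Step 3: Comparison with $\Higgs_N$}
Let $\sG$ be the orbibundle corresponding to $(G,0)$. The varieties $X'/\Gamma$ and
$X$ have rational singularities, so $(Rg_*\sO_{X'})^\Gamma=\sO_X$. The Leray
spectral sequence for $h\circ f'$ and \eqref{eq:split} give an exact sequence
\[
0\to(R^1h_*\End G)^\Gamma\to R^1f_*\End\sG\to
\bigl(h_*(\End G\otimes\sH)\bigr)^\Gamma\to0.
\]
The first term is torsion and the last is torsion free. Sections of
$(R^1f_*\End\sG)/\mathrm{torsion}$ are thus the same as equivariant maps
$\sV\to\End G$. Commutativity, nilpotence and compatibility with morphisms can be
tested on a general fibre, where the definitions on both sides agree. Therefore
$\mathsf C\cong\Higgs_N$. We let $\Tw$ be the composition with the equivalence of
Step~1. The remaining assertions hold by construction. \qed

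\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:sc}}

Theorem~\ref{thm:sc} is the combination of Theorems~\ref{thm:split}(2) and
\ref{thm:corr}. For Theorem~\ref{thm:main}, Fact~\ref{fact:ab} gives a fibration
$f$ with $K_X+\Delta+\det\sE\equiv f^*A$ and $A$ ample. Since $K_X+\Delta$ and
$\det\sE$ are nef, both are $f$-numerically trivial. The first is semiample, so it
is $\bQ$-linearly equivalent to a pull-back from $Y$. Hence $f$ is a Calabi--Yau
fibration and $\sE\in\Nef(X/Y)$. Apply Theorems~\ref{thm:split}(1) and
\ref{thm:corr}. \qed

\subsection{Proof of Corollary~\ref{cor:HK} (``Lagrangian fibrations'')}

By \cite{Mat00,Mat05}, the map $f$ is flat and $R^1f_*\sO_X\cong\Omega^1_{\bP^n}$.
Every Higgs field on $\bP^n$ is nilpotent, as there are no symmetric differentials.
By Theorem~\ref{thm:sc}, it remains to show that a nef orbibundle $\sG$ is a
pull-back from $\bP^n$.

If $D\subset\bP^n$ is a prime divisor and $f^*D=m\cdot D'$, then primitivity shows
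that $\sO_X(D')$ is a pull-back. So $D'$ is the pull-back of a divisor, and $m=1$.
We may assume that $\bP^n\setminus Y^\circ$ is a divisor. Let $B_0$ be the
complement of its singular locus, and set $X_0:=f^{-1}(B_0)$. Both sets are big.
For a small ball $V\subseteq B_0$, the map $\pi_1(F)\to\pi_1(f^{-1}V)$ is
surjective, because the multiplicities of the divisors over $V\setminus Y^\circ$
have no common factor.

By Remark~\ref{rem:orbi} and Theorem~\ref{thm:split}(2), the bundle
$\sG|_{f^{-1}V}$ is therefore a sum of torsion line bundles. Each is determined by
a character $\chi:\Lambda\to\mu_m$, and each character that occurs defines a section
of $R^1f_*\mu_m$ over $B_0$. Consider the exact sequence
\[
H^1(X_0,\mu_m)\to H^0(B_0,R^1f_*\mu_m)\to H^2(B_0,\mu_m)\to H^2(X_0,\mu_m).
\]
The first group vanishes and the last map is injective by primitivity. So all $\chi$
are trivial, and $f^*f_*\sG\to\sG$ is an isomorphism on $X_0$. Both sheaves are
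reflexive, by Lemma~\ref{lem:zp} and flatness, so it is an isomorphism on $X$.
Faithful flatness shows that $f_*\sG$ is locally free. \qed

\subsection{Proof of Corollary~\ref{cor:chow} (``Vanishing in the Chow ring'')}

The fibration of Theorem~\ref{thm:main} has $\dim Y<k$, and
$g^*\sE\cong\Phi(G,\theta)$ by Theorems~\ref{thm:split}(2) and \ref{thm:corr}. On a
smooth modification of $Y'$, the kernels of the iterates of $\theta$ extend to a
filtration of $G$ by subbundles, on whose quotients $\theta$ vanishes. On a smooth
modification of $X'$ that maps to it, $\sE$ and $G$ are thus filtered with the same
quotients, and have the same Chern classes in the Chow ring. Chern monomials of $G$
of degree $k$ vanish for reasons of dimension. Pushing forward to $X$ gives the
claim. \qed

\end{document}
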